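# On the failure of the $\mathfrak M_H(G)$-conjecture

Claude

*Autonomous unpublished manuscript*

## Introduction

The aim of this paper is to disprove the $\mathfrak M_H(G)$-conjecture of Coates, Fukaya, Kato, Sujatha and Venjakob in its original form. Let $E$ be an elliptic curve over $\mathbb Q$ with good ordinary reduction at a prime $p\geq5$. Put $K_\infty:=\mathbb Q(E[p^\infty])$, $G:=\mathrm{Gal}(K_\infty/\mathbb Q)$ and $H:=\mathrm{Gal}(K_\infty/\mathbb Q^{cyc})$, and let $X$ be the Pontryagin dual of the $p$-primary Selmer group of $E$ over $K_\infty$. Conjecture 5.1 in [CFKSV] asserts that the quotient of $X$ by its $p$-primary submodule is finitely generated over the Iwasawa algebra $\Lambda(H)$. This property provides $X$ with a characteristic element, so the formulation of the $GL_2$ main conjecture in loc. cit. depends on it. We show in Thm. 4.5 that it fails for $p=5$ and the curve
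$$y^2+y=x^3-29986\,x-1918111 .$$

Schneider and Venjakob ([SV]) observed that $\Lambda(G)$ is a skew power series ring in one variable over $\Lambda(H)$, and that a module which is finitely generated over $\Lambda(H)$ is presented by a monic linear polynomial in this variable. Its twists therefore have monic characteristic polynomials, whose total degree cannot change under a congruence. In sections 1 and 2 we give a related test for the conjecture: twists by congruent representations of $G$ must have the same invariants $\mu$ and $\lambda$, even when $\mu>0$.

In section 3 we suppose that $E[p]$ is induced from a real quadratic field. Then the dual of the Tate module is congruent to a quadratic twist of itself, and complex conjugation forces the $\mu$-invariant attached to it to be positive. In section 4 we find, for the above curve, two congruent representations of this kind of which exactly one has $\mu=\lambda=1$. All computations can be checked by hand. The last section extends the result to quadratic twists of the curve and to larger towers.

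The conjecture is known when, possibly after an isogeny, the dual Selmer group over the cyclotomic extension of a sufficiently large base field is finitely generated over $\mathbb Z_p$ ([CFKSV] §5). It has been related to the growth of $\mu$-invariants in [CSS] and [CS] and to congruences in [Lim]. We know of no earlier counterexample.

The alternating sums in section 1 are the invariants of the Akashi series of [CSS] and [CFKSV], and Lemma 1.1 will be familiar to experts. For $\mu=0$ the invariance of $\lambda$ under congruences goes back to [GV]. The complexes in section 2 are Selmer complexes as in [Nek] and [FK]. The way we produce a positive $\mu$-invariant is that of Greenberg ([Gre] Prop. 5.7) and Drinen ([Dri]), applied to $\mathrm{End}(E[p])$ instead of $E[p]$. The dihedral extension of $\mathbb Q$ behind the example is of the type studied in [Shi].

We do not decide whether $X$ is $\Lambda(G)$-torsion for our curve. The method also says nothing about curves whose representation on $E[p]$ is surjective.

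## 0. Notations and recollections

Throughout $p\geq5$. Unadorned tensor products are over $\mathbb Z_p$, the symbol $\vee$ denotes the Pontryagin dual, and $G_k$ is the absolute Galois group of a field $k$.

Until the end of section 1, $G$ may be any compact $p$-adic Lie group without elements of order $p$, and $H$ any closed normal subgroup with $\Gamma:=G/H\cong\mathbb Z_p$. We fix $\gamma\in G$ whose image generates $\Gamma$ and put
$$t:=\gamma-1,\qquad R:=\Lambda(H),\qquad S:=\Lambda(G).$$
The rings $R$ and $S$ are noetherian of finite global dimension ([Laz], [Bru], [Ser]), and finitely generated modules over them have projective covers. For an open pro-$p$ subgroup $G_1\subseteq G$ the ring $\Lambda(G_1)$ has no zero divisors ([Neu]). The *rank* of an $S$-module is its rank over one fixed such subring.

The category $\mathfrak M_H(G)$ consists of the finitely generated $S$-modules $M$ such that $p^nM$ is finitely generated over $R$ for some $n$. This is the condition in the introduction, since the $p$-primary submodule of $M$ has finite exponent. The category is closed under submodules, quotients and extensions.

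A nonzero $f\in\Lambda(\Gamma)=\mathbb Z_p[[t]]$ is the product of $p^{\mu(f)}$, a distinguished polynomial of degree $\lambda(f)$, and a unit. The invariants $\mu$ and $\lambda$ of a finitely generated torsion $\Lambda(\Gamma)$-module are those of its characteristic power series. They are additive in exact sequences.

A *lattice* is a finitely generated free $\mathbb Z_p$-module $L$ with a continuous action of $G$. We write $L^*$ for its dual and $L(\chi)$ for its twist by a character $\chi$. If $P$ is finitely generated and projective over $S$, resp. $R$, then so is $P\otimes L^*$ with the diagonal action. Hence $(P\otimes L^*)_H$ is free of finite rank over $\Lambda(\Gamma)$, resp. $\mathbb Z_p$. For a finitely generated $S$-module $M$ it follows that the $H_i(H,M\otimes L^*)$ are finitely generated $\Lambda(\Gamma)$-modules, almost all zero.

## 1. Congruent twists

By [SV] §4 we have $S=R[[t;\sigma,\sigma-\mathrm{id}]]$, where $\sigma$ is conjugation by $\gamma$. Let $Y$ be an $S$-module which is finitely generated over $R$. According to [SV] Prop. 2.2 and Remark 2.3 there is an exact sequence
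$$0\longrightarrow S\otimes_R{}^\sigma Y\xrightarrow{\ t\otimes1-1\otimes t\ }S\otimes_RY\longrightarrow Y\longrightarrow0\tag{1}$$
whose first two terms are isomorphic.

**Lemma 1.1:** *For $M$ in $\mathfrak M_H(G)$ and any lattice $L$ we have:*

*i. $M$ has rank zero;*

*ii. the $\Lambda(\Gamma)$-modules $V_i:=H_i(H,M\otimes L^*)$ are torsion, and the integers $\sum_i(-1)^i\mu(V_i)$ and $\sum_i(-1)^i\lambda(V_i)$ depend only on $M$ and the $G$-module $L/pL$.*

Proof: Both assertions pass to extensions. We may therefore assume that $M$ is either killed by $p$ or finitely generated over $R$. In the first case i. is clear, the $V_i$ are killed by $p$, and $M\otimes L^*$ itself depends only on $L/pL$.

In the second case i. is read off from (1). Choose a finite resolution $Q_\bullet$ of $M$ by finitely generated projective $R$-modules. The $V_i$ are the homology groups of $(Q_\bullet\otimes L^*)_H$, so they are finitely generated over $\mathbb Z_p$. The sequence (1) for the pair $\mathbb Z_p\subseteq\Lambda(\Gamma)$ shows that the characteristic power series of $V_i$ is the characteristic polynomial of $t$ on $V_i\otimes\mathbb Q_p$. Hence $\mu(V_i)=0$ and
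$$\sum_i(-1)^i\lambda(V_i)=\sum_j(-1)^j\,\mathrm{rank}_{\mathbb Z_p}(Q_j\otimes L^*)_H=\sum_j(-1)^j\dim_{\mathbb F_p}(Q_j\otimes L^*/pL^*)_H .\qquad\square$$

**Proposition 1.2:** *Let $M$ in $\mathfrak M_H(G)$ satisfy $|\mathrm{Ext}^1_S(M,A)|\leq|\mathrm{Hom}_S(M,A)|$ for every simple $S$-module $A$. Then, for any lattice $L$, the module $M_L:=(M\otimes L^*)_H$ is the cokernel of a square matrix over $\Lambda(\Gamma)$ with nonzero determinant $f_L$. The invariants $\mu(f_L)$ and $\lambda(f_L)$ depend only on $M$ and $L/pL$.*

Proof: Let $P_1\to P_0\to M\to0$ be a minimal projective presentation. For simple $A$ we have $\mathrm{Hom}_S(P_0,A)=\mathrm{Hom}_S(M,A)$ and $\mathrm{Hom}_S(P_1,A)=\mathrm{Ext}_S^1(M,A)$. The assumption therefore says that $P_1$ is isomorphic to a direct summand of $P_0$. Since $M$ has rank zero we obtain $P_1\cong P_0$. The kernel of $P_1\to P_0$ is then torsion free of rank zero, hence zero.

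It follows that $H_*(H,M\otimes L^*)$ is computed by a single square matrix over $\Lambda(\Gamma)$. Its cokernel is torsion by Lemma 1.1.ii. So its determinant is nonzero and the higher homology vanishes. The last assertion now also follows from Lemma 1.1.ii. $\square$

## 2. A modified Selmer module

From now on $E$, $K_\infty$, $G$, $H$ and $X$ are as in the introduction, and we assume that $E[p]$ is irreducible. Since $p\geq5$ the group $G\subseteq GL_2(\mathbb Z_p)$ has no element of order $p$.

Let $\Sigma$ consist of $p$ and the primes of bad reduction. Let $G_\Sigma$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $\Sigma$ and $\infty$. We fix an embedding $\overline{\mathbb Q}\subseteq\overline{\mathbb Q}_p$. Reduction gives, for the Tate module $T$ of $E$, an exact sequence of $G_{\mathbb Q_p}$-modules $0\to T^+\to T\to T^-\to0$ with $T^-$ unramified of rank one.

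For a discrete $p$-primary $G$-module $A$ let $\mathcal H^*(A)$ be the cohomology of the mapping fibre of the map of cochain complexes
$$C^\bullet(G_\Sigma,T\otimes A)\longrightarrow C^\bullet(G_{\mathbb Q_p},T^-\otimes A).$$
This is a cohomological functor in $A$ which commutes with direct limits. It sits in an exact sequence
$$\cdots\to H^{i-1}(\mathbb Q_p,T^-\otimes A)\to\mathcal H^i(A)\to H^i(G_\Sigma,T\otimes A)\to H^i(\mathbb Q_p,T^-\otimes A)\to\cdots\tag{2}$$
We freely use Tate's duality theorems and Euler characteristic formulas ([NSW] Chap. VII and VIII).

**Lemma 2.1:** *For finite $A$ we have:*

*i. $\mathcal H^i(A)=0$ for $i\neq1,2$;*

*ii. $\mathcal H^1(A)$ and $\mathcal H^2(A)$ are finite of the same order;*

*iii. if $\Sigma$ has at least three elements then $\mathcal H^2(A)\to H^2(\mathbb Q_\ell,T\otimes A)$ is surjective for every $\ell\in\Sigma\setminus\{p\}$.*

Proof: By irreducibility $T=T^+\oplus gT^+$ for some $g\in G$. An element of $\mathcal H^0(A)$ is $G$-invariant and lies in $T^+\otimes A$. It therefore also lies in $gT^+\otimes A$ and is zero.

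By the Poitou–Tate sequence the map
$$H^2(G_\Sigma,T\otimes A)\longrightarrow\bigoplus_{v\in\Sigma'}H^2(\mathbb Q_v,T\otimes A)$$
is surjective for every proper subset $\Sigma'\subset\Sigma$. Taking $\Sigma'=\{p,\ell\}$ gives iii. Since $E$ has a bad prime we may always take $\Sigma'=\{p\}$. As $G_\Sigma$ and $G_{\mathbb Q_p}$ have cohomological $p$-dimension at most two, this gives $\mathcal H^i(A)=0$ for $i\geq3$.

Both eigenspaces of complex conjugation in $T\otimes A$ have order $|A|$. So the global Euler characteristic of $T\otimes A$ and the local one of $T^-\otimes A$ both equal $|A|^{-1}$. This proves ii. $\square$

In particular $\mathcal H^1$ is left exact. The module $I:=S^\vee$ carries two commuting actions of $G$. We use the first to form $\mathcal H^1(I)$ and the second to make
$$\widetilde X:=\mathcal H^1(I)^\vee$$
into a compact $S$-module. The identity $A^\vee=\mathrm{Hom}_G(A,I)$ gives a natural map
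$$\mathcal H^1(A)\longrightarrow\mathrm{Hom}_S(\widetilde X,A)\tag{3}$$
into the continuous homomorphisms. It is bijective for $A=I$, and both sides are left exact. Hence it is bijective whenever $A^\vee$ is finitely generated over $S$. By Nakayama's lemma $\widetilde X$ is finitely generated.

**Lemma 2.2:** *If $X$ lies in $\mathfrak M_H(G)$ then so does $\widetilde X$.*

Proof: By Shapiro's lemma $H^1(G_\Sigma,T\otimes I)$ is the group of classes in $H^1(K_\infty,E[p^\infty])$ which are unramified outside $\Sigma$. At a place $w\nmid p$ of $K_\infty$ the image of the Kummer map is zero. For $w\mid p$ the field $K_{\infty,w}$ contains $\mu_{p^\infty}$, and by [CG] Prop. 4.3 the Kummer image is the kernel of
$$H^1(K_{\infty,w},E[p^\infty])\longrightarrow H^1(K_{\infty,w},T^-\otimes\mathbb Q_p/\mathbb Z_p).$$
Hence the image of $\mathcal H^1(I)$ in $H^1(G_\Sigma,T\otimes I)$ contains the Selmer group, and the quotient embeds into the sum of the groups $H^1(\mathbb Q_v,T\otimes I)$ for $v\in\Sigma\setminus\{p\}$. In view of (2) it suffices to see that these groups and $H^0(\mathbb Q_p,T^-\otimes I)$ have duals which are finitely generated over $R$.

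These groups are coinduced from the decomposition groups $D_v\subseteq G$, namely from $H^1(K_{\infty,w},E[p^\infty])$ and $T^-\otimes\mathbb Q_p/\mathbb Z_p$, respectively. Both have finitely generated duals over $\mathbb Z_p$, because for $w\nmid p$ the maximal pro-$p$ quotient of $G_{K_{\infty,w}}$ is procyclic. It remains to note that each $HD_v$ is open in $G$. $\square$

In what follows $\chi$ always denotes a continuous character $\Gamma\to1+p\mathbb Z_p$. We put $\Gamma_n:=\Gamma/\Gamma^{p^n}$.

**Proposition 2.3:** *Suppose that $X$ lies in $\mathfrak M_H(G)$. Then one can attach to each lattice $L$ a nonzero $f_L\in\mathbb Z_p[[t]]$ such that:*

*i. $\mu(f_L)$ and $\lambda(f_L)$ depend only on $L/pL$;*

*ii. for every $\chi$ the groups $\mathcal H^1(L(\chi)\otimes\mathbb Q_p/\mathbb Z_p)$ and $\mathbb Z_p/f_L(\chi(\gamma)-1)\mathbb Z_p$ are both infinite or have the same finite order;*

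*iii. if $\mu(f_L)=0$ then the dimension of $\mathcal H^1(L\otimes\mathbb F_p[\Gamma_n])$ is bounded in $n$.*

Proof: Let $A$ be finite and choose an exact sequence $0\to A\to I^m\to A'\to0$. By (3) the group $\mathrm{Ext}^1_S(\widetilde X,A)$ is the cokernel of $\mathcal H^1(I^m)\to\mathcal H^1(A')$, so it embeds into $\mathcal H^2(A)$. By Lemmas 2.1.ii and 2.2 we may therefore apply Prop. 1.2 to $\widetilde X$. This defines $f_L$ and proves i.

Again by (3), the first group in ii. is dual to $\widetilde X_L/(\gamma-\chi(\gamma))\widetilde X_L$. This is the cokernel of a square matrix over $\mathbb Z_p$ with determinant $f_L(\chi(\gamma)-1)$. The group in iii. is dual to a quotient of $\widetilde X_L/p\widetilde X_L$, which is finite if $\mu(f_L)=0$. $\square$

## 3. Real quadratic fields

We now impose the following condition.

$(*)$ *There is a real quadratic field $F$ in which $p$ splits such that $E[p]=C\oplus C'$, where the lines $C$ and $C'$ are stable under $G_F$ and are interchanged by the other elements of $G_{\mathbb Q}$.*

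Let $\alpha,\alpha'$ be the characters of $G_F$ on $C,C'$. Their product is the mod $p$ cyclotomic character $\omega$. Let $\mathfrak p$ be the prime of $F$ given by our embedding, and $\mathfrak p'$ its conjugate. Inertia at $\mathfrak p$ acts on $E[p]$ through the distinct characters $\omega$ and $1$. Hence $E[p]$ is indeed irreducible, and we may label the lines so that $C=T^+/pT^+$. Then $\alpha'$ is unramified at $\mathfrak p$ and agrees with $\omega$ on inertia at $\mathfrak p'$.

Let $\varepsilon$ be the quadratic character of $F$, which factors through $G$. We fix an even character $\psi:G\to\{\pm1\}$ and put
$$L:=T^*(\psi),\qquad L':=T^*(\psi\varepsilon).$$
The endomorphism $\iota$ of $E[p]$ which is $1$ on $C$ and $-1$ on $C'$ induces an isomorphism
$$L/pL\cong L'/pL'.\tag{4}$$

The module $W:=T\otimes L/pL=\mathrm{End}(E[p])(\psi)$ decomposes as
$$W=W_d\oplus W_a,$$
where $W_d$ and $W_a$ consist of the endomorphisms which are diagonal, resp. antidiagonal, with respect to $C\oplus C'$. The same holds for $L'$, and (4) respects these decompositions. The quotient $T^-\otimes L/pL$ splits correspondingly into two lines $W_d^-\opl W_a^-$ (we write $\opl$ for $\oplus$), where $W_a^-=\mathrm{Hom}(C,C')(\psi)$.

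**Lemma 3.1:** *The dimension of $\mathcal H^1(L\otimes\mathbb F_p[\Gamma_n])$ is at least $p^n-2$.*

Proof: Since $F$ is real, complex conjugation preserves $C$ and $C'$, and it acts on them with opposite signs. So it acts on $W_a$ by $-1$. The global Euler characteristic formula gives
$$\dim H^1(G_\Sigma,W_a\otimes\mathbb F_p[\Gamma_n])\geq2p^n .$$
There is only one prime above $p$ in $\mathbb Q^{cyc}$. Shapiro's lemma and the local formula therefore give
$$\dim H^1(\mathbb Q_p,W_a^-\otimes\mathbb F_p[\Gamma_n])\leq p^n+2 .$$
Now use (2). $\square$

For any lattice $N$ let $\partial_N:\mathcal H^1(N/pN)\to\mathcal H^2(N/pN)$ be the connecting map of the sequence $0\to N/pN\to N/p^2N\to N/pN\to0$.

**Proposition 3.2:** *Assume $(*)$ and the following:*

*a. $\mathcal H^1(L/pL)$ has dimension two;*

*b. $\partial_{L(\chi)}$ is injective for some but not for all $\chi$;*

*c. $\partial_{L'(\chi)}$ is injective for no $\chi$.*

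*Then $X$ does not lie in $\mathfrak M_H(G)$.*

Proof: Suppose that it does. Let $N$ be $L(\chi)$ or $L'(\chi)$ and put $A:=N\otimes\mathbb Q_p/\mathbb Z_p$. Left exactness gives $\mathcal H^1(A)[p^n]=\mathcal H^1(A[p^n])$. By a. and (4) this group has order $p^2$ for $n=1$. Hence $\mathcal H^1(A)$ has order $p^2$ if $\partial_N$ is injective, and order at least $p^3$ otherwise.

By Lemma 3.1 and Prop. 2.3.iii we have $f_L=pg$ with $g=g_0+g_1t+\ldots$ in $\mathbb Z_p[[t]]$. As $\chi$ varies, $x=\chi(\gamma)-1$ runs through $p\mathbb Z_p$, and
$$g(x)\equiv g_0+g_1x\mod p^2 .$$
According to b. and Prop. 2.3.ii, the valuation of $g(x)$ is one for some $x$ and at least two for another. This forces $g_0\in p\mathbb Z_p$ and $g_1\in\mathbb Z_p^\times$. In other words $\mu(f_L)=\lambda(f_L)=1$.

By (4) and Prop. 2.3.i the series $f_{L'}$ is then a unit times $p(t-x_0)$ for some $x_0\in p\mathbb Z_p$. Its value at $x_0+p$ has valuation two. This contradicts c. $\square$

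## 4. A curve of conductor $29^2\cdot89$

From now on $p=5$, and $E$ is the curve $y^2+y=x^3-29986x-1918111$. Its invariants are
$$c_4=29\cdot49632,\qquad\Delta=29^3\,(4136^3-27\cdot29\cdot9123^2)=29^3\cdot89^5,\qquad j=49632^3/89^5,$$
where $49632=2^5\cdot3\cdot11\cdot47$. So $\Sigma=\{5,29,89\}$, the reduction at $89$ is multiplicative, and $E$ has no complex multiplication. The reduction $y^2+y=x^3-x-1$ at $5$ has three points over $\mathbb F_5$ and is therefore ordinary.

We put $F:=\mathbb Q(\sqrt{29})$ and
$$u:=\tfrac12(5+\sqrt{29}),\qquad\pi:=u+1,\qquad\text{so that}\quad u^2=5u+1,\quad\pi^2=7\pi-5 .$$
The field $F$ has class number one, $u$ is a unit of norm $-1$, and $\pi$ is totally positive of norm $5$. The prime $89$ is inert in $F$. We choose the $5$-adic embedding so that $u\equiv16\bmod25$. Then $\mathfrak p'=(\pi)$. Finally let $r:=\sqrt\pi$ and $F_1:=F(r)$.

**Lemma 4.1:** *The condition $(*)$ holds for this field $F$, and $\alpha'^{\,2}$ is the quadratic character of $F_1/F$.*

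Proof: The modular curve $X_0(5)$ has a coordinate $s$ over $\mathbb Q$ with $j=(s^2+10s+5)^3/s$ ([Kle]). Since $j(E)\neq0,1728$, the solutions $s$ correspond bijectively and Galois equivariantly to the lines in $E[5]$. From $\pi^3=44\pi-35$ and $\pi^6=10472\pi-8455$ we get
$$\pi^6+10\cdot89\,\pi^3+5\cdot89^2=49632\,\pi .$$
So $s=\pi^3/89\in F\setminus\mathbb Q$ is a solution. Together with its conjugate it gives the lines in $(*)$.

The character $\alpha'^{\,2}$ is quadratic and trivial on all complex conjugations. It is ramified at $\mathfrak p'$ and unramified at $\mathfrak p$. Inertia at $89$ is unipotent and so acts trivially on $C'$. Over $F$ the curve $E$ is the twist by $\sqrt{29}$ of
$$y^2=x^3-1034x-\tfrac14\cdot9123\sqrt{29},$$
which has good reduction at $(\sqrt{29})$. Hence inertia at this prime acts on $T$ through $\pm1$, and $\alpha'^{\,2}$ is ramified only at $\mathfrak p'$.

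Its field is therefore $F(\sqrt{e\pi})$ for a totally positive unit $e$. Since $u$ has norm $-1$, such a unit is a square. $\square$

A superscript $-$ on a group attached to $F_1$ will denote the $(-1)$-eigenspace of $\mathrm{Gal}(F_1/F)$. Let $U$ be the unit group of $F_1$.

**Lemma 4.2:** *i. $F_1$ has class number one, and it has only one prime above each of $\mathfrak p$, $\mathfrak p'$ and $(\sqrt{29})$;*

*ii. an element of $(U/U^5)^-$ which is a local fifth power at all primes above $\mathfrak p$ and $89$ is trivial;*

*iii. the prime $89$ is inert in $\mathbb Q(\sqrt{145})$, and the unit $12+\sqrt{145}$ is not a fifth power modulo $89$.*

Proof: We use the elements
$$\beta:=\tfrac12(u-2+r),\qquad\eta:=\tfrac12(u+2+3r).$$
They satisfy $\beta^2-(u-2)\beta+1=0$ and $\eta^2-(u+2)\eta-1=0$. So they are units of relative norm $\pm1$ and define classes in $(U/U^5)^-$.

i. The residue classes of $\pi$ modulo $\mathfrak p$ and $(\sqrt{29})$ are $2\in\mathbb F_5$ and $18\in\mathbb F_{29}$. Neither is a square, so these primes are inert, whereas $\mathfrak p'=(r)^2$.

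The equation of $\beta$ has discriminant $\pi$. Hence the totally real field $F_1$ has discriminant $29^2\cdot5$, and its Minkowski bound is less than $7$. The primes $2$ and $3$ are inert in $F$, and the equation of $\beta$ is irreducible modulo $2$. So the only prime of norm less than $7$ is the principal ideal $(r)$.

ii. By Dirichlet's theorem $(U/U^5)^-$ has dimension two. It suffices to show that at $\mathfrak p$ the unit $\eta$ is a fifth power and $\beta$ is not, and that $\eta$ is not a fifth power at some prime above $89$.

The completion at $\mathfrak p$ is the unramified quadratic extension of $\mathbb Q_5$. Modulo $25$ we have there $\beta^2\equiv14\beta-1$ and $\eta^2\equiv18\eta+1$. This gives
$$\beta^3\equiv1-5(\beta+3),\qquad\eta^3\equiv18,\qquad\eta^{12}\equiv1 .$$
The element $\beta+3$ is a unit, since the residue class of $\beta$ does not lie in $\mathbb F_5$. A principal unit of this field is a fifth power exactly if it is $\equiv1\bmod25$. This settles the claims at $\mathfrak p$.

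Since $25\nmid89^2-1$, an element $x\in\mathbb F_{89^2}^\times$ of order divisible by $5$ is not a fifth power. For $\xi:=x^{88}$ we have $\xi+\xi^{-1}=\mathrm{Tr}(x)^2/\mathrm N(x)-2$. The primitive fifth roots of unity $\zeta$ are characterized by $\zeta+\zeta^{-1}\in\{9,-10\}$, these being the roots of $z^2+z-1$ in $\mathbb F_{89}$.

Now $(25u+55)^2=5875u+3650\equiv\pi\bmod89$. So there is a prime above $89$ modulo which $r\equiv25u+55$ and $\eta\equiv38u+39$. This residue class has trace $1$ and norm $11$. For it we obtain $\xi+\xi^{-1}=11^{-1}-2=-10$, as required.

iii. Modulo $89$ the number $5$ is a square and $29$ is not. For $x=12+\sqrt{145}$ we find in $\mathbb F_{89}$
$$\xi+\xi^{-1}=-578=45,\qquad\xi^3+\xi^{-3}=32,\qquad\xi^9+\xi^{-9}=9 .\qquad\square$$

We take for $\psi$ the quadratic character of $\mathbb Q(\sqrt5)\subseteq K_\infty$. It is even and reduces to $\omega^2$. Put $\ell:=89$. Then $\psi(\ell)=1$ and $\varepsilon(\ell)=-1$.

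We need coordinates at $\ell$. All our local cohomology in degree one is that of the quotient $\mathbb Z_5\rtimes\widehat{\mathbb Z}$ of $G_{\mathbb Q_\ell}$. This quotient is generated by a Frobenius element $\phi$ and an inertia element $\tau$ with $\phi\tau\phi^{-1}=\tau^\ell$.

Since $\ell\equiv-1\bmod5$, Tate's uniformization gives a basis $e_1,e_2$ of $T$ in which $\phi=\pm\mathrm{diag}(\ell,1)$ and $\tau$ is upper unipotent. As $\phi$ interchanges $C$ and $C'$, we may scale $e_2$ so that these lines are spanned by $e_1+e_2$ and $e_1-e_2$. Because $\mathrm{ord}_\ell\Delta=5$, we may then choose $\tau$ to act by $1+5e_{12}$, where the $e_{ij}$ are the matrix units. With $h:=e_{11}-e_{22}$ we have
$$W_d=\langle1,\ e_{12}+e_{21}\rangle,\qquad W_a=\langle h,\ e_{12}-e_{21}\rangle .\tag{5}$$
Both modules are unramified at $\ell$, with Frobenius eigenvalues $1$ and $-1$. In particular $H^1(\mathbb Q_\ell,W_a)$ and $H^2(\mathbb Q_\ell,W)$ both have dimension two.

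**Proposition 4.3:** *Restriction to $\mathbb Q_\ell$ induces isomorphisms*
$$\mathcal H^1(L/5L)\xrightarrow{\ \sim\ }H^1(\mathbb Q_\ell,W_a)\subseteq H^1(\mathbb Q_\ell,W),\qquad\mathcal H^2(L/5L)\xrightarrow{\ \sim\ }H^2(\mathbb Q_\ell,W).$$

Proof: Inertia at $5$ acts on $W_d^-$ by $\omega^2$ and on $W_a^-$ by $\omega$, so neither line has invariants. By (2) the group $\mathcal H^1(L/5L)$ is the direct sum of the groups
$$\mathcal S_?:=\ker\big(H^1(G_\Sigma,W_?)\to H^1(\mathbb Q_5,W_?^-)\big),\qquad ?=d,a .$$

We first show that $\mathcal S_d=0$. We have $W_d=\mathbb F_5(\psi)\oplus\mathbb F_5(\psi\varepsilon)$, and each summand maps isomorphically onto $W_d^-$.

A class in $H^1(G_\Sigma,\mathbb F_5(\psi))$ is an $\mathbb F_5$-valued idele class character of $\mathbb Q(\sqrt5)$ on which conjugation acts by $-1$. It is unramified at the primes above $29$ and $89$, whose norms are $\equiv-1\bmod5$. The $(-1)$-eigenspace of the units of $\mathbb Q_5(\sqrt5)$ modulo fifth powers has dimension one. It is generated by the global unit
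$$(1+\sqrt5)/(1-\sqrt5)\equiv1+2\sqrt5\mod5 .$$
So the character is unramified everywhere, and hence zero.

It follows that an element of $\mathcal S_d$ is an $\mathbb F_5$-valued idele class character of $\mathbb Q(\sqrt{145})$ which is trivial at $5$. It is unramified at the prime of norm $29$. By Lemma 4.2.iii it is then unramified at $89$ as well. Since the class number of this field is $4$, the character is zero.

Next we show that $\mathcal S_a$ injects into $H^1(\mathbb Q_\ell,W_a)$. The module $W_a$ is induced from the $G_F$-module $\mathrm{Hom}(C,C')(\psi)$, whose character is
$$\alpha^{-1}\alpha'\omega^2=\alpha'^{\,2}\omega .$$
By Shapiro's lemma, Lemma 4.1 and Kummer theory, $H^1(G_\Sigma,W_a)$ consists of the classes in $(F_1^\times/F_1^{\times5})^-$ whose valuations outside $\Sigma$ are divisible by $5$. The classes in $\mathcal S_a$ are those which are fifth powers at $\mathfrak p$.

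Suppose that such a class is also trivial above $89$. Its valuations above $5$ and $29$ are divisible by $5$, because these primes are fixed by $\mathrm{Gal}(F_1/F)$. As $F_1$ has class number one, the class comes from $(U/U^5)^-$. By Lemma 4.2.ii it is trivial.

Thus the first map of the assertion is well defined and injective. The second is surjective by Lemma 2.1.iii. Their targets have dimension two, and their sources have equal dimension by Lemma 2.1.ii. So both are bijective. $\square$

By (4) the same statement holds for $L'$. The maps $\partial_{L(\chi)}$ and $\partial_{L'(\chi)}$ can therefore be computed locally at $\ell$.

**Lemma 4.4:** *Let $B$ be the twist of $\mathrm{End}(T/25T)$ by an unramified character of $G_{\mathbb Q_\ell}$ with value $c\equiv\pm1\bmod5$ at $\phi$, and let $\overline B_a\subseteq\overline B:=B/5B$ be the antidiagonal part. The connecting map*
$$H^1(\mathbb Q_\ell,\overline B_a)\longrightarrow H^2(\mathbb Q_\ell,\overline B)$$
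*is injective if and only if $c\equiv1\bmod5$ and $c\not\equiv\ell^2\bmod25$.*

Proof: The element $\phi$ acts on $1,h,e_{12},e_{21}$ with eigenvalues $c,c,c\ell,c\ell^{-1}$. Write $B=B_+\oplus B_-$ according to whether the eigenvalue is $\equiv1$ or $\equiv-1\bmod5$. The element $\tau$ acts by $1+5D$ with $D:=[e_{12},\,\cdot\,]$. We have
$$D1=De_{12}=0,\qquad Dh=-2e_{12},\qquad De_{21}=h ,$$
so $D$ maps $B_\pm$ into $B_\mp$.

A cocycle with values in $B$ is given by its values $x$ at $\phi$ and $y$ at $\tau$. The relation $\phi\tau=\tau^\ell\phi$ imposes the single condition
$$(\phi-\ell)y-5\tbinom\ell2Dy-5\ell Dx=0 .\tag{6}$$
Reducing modulo $5$ we see that the classes in $H^1(\mathbb Q_\ell,\overline B)$ are uniquely represented by the pairs $(\overline x,\overline y)\in\overline B_+\times\overline B_-$.

Choose a lift $(x,y)\in B_+\times B_-$ of such a pair. The $B_+$-component of (6) can always be achieved by altering $y$ by an element of $5B_+$, because $\phi-\ell$ is invertible on $B_+$. The $B_-$-component of the left hand side is
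$$o(\overline x,\overline y):=(\phi-\ell)y+5Dx,$$
and it is unchanged when $x$ and $y$ are altered by elements of $5B$. So a class is killed by the connecting map exactly if $o(\overline x,\overline y)=0$.

Suppose that $c\equiv1\bmod5$. By (5) the classes in $H^1(\mathbb Q_\ell,\overline B_a)$ are the pairs $(ah,\,b(e_{12}-e_{21}))$ with $a,b\in\mathbb F_5$, and
$$o=\big(b\ell(c-1)-10a\big)e_{12}-b\ell^{-1}(c-\ell^2)e_{21}.$$
This has a nontrivial zero if and only if $c\equiv\ell^2\bmod25$.

Suppose that $c\equiv-1\bmod5$. Then the classes are the pairs $(a(e_{12}-e_{21}),\,bh)$, and
$$o=\big(b(c-\ell)-5a\big)h .$$
Since $c\equiv\ell\bmod5$, this always has a nontrivial zero. $\square$

**Theorem 4.5:** *For the curve $y^2+y=x^3-29986x-1918111$ and the good ordinary prime $p=5$, the dual Selmer group $X$ over $\mathbb Q(E[5^\infty])$ does not lie in $\mathfrak M_H(G)$.*

Proof: We verify the assumptions of Prop. 3.2. Condition $(*)$ is Lemma 4.1, and a. follows from Prop. 4.3. Restriction to $\mathbb Q_\ell$ commutes with connecting maps. So Prop. 4.3 identifies $\partial_{L(\chi)}$ and $\partial_{L'(\chi)}$ with the maps of Lemma 4.4 for $c=\chi(\phi)$ and $c=-\chi(\phi)$, respectively. This gives c.

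Since $89^4\not\equiv1\bmod25$, the element $\phi$ generates $\Gamma$. Hence $\chi(\phi)$ takes every value in $1+5\mathbb Z_5$, and b. follows. $\square$

## 5. Twists and larger towers

The condition that $p^nM$ be finitely generated over $\Lambda(H)$ is unaffected by replacing $H$ by an open subgroup. This allows us to pass from Thm. 4.5 to infinitely many curves and to arbitrary base fields.

**Proposition 5.1:** *The assertion of Thm. 4.5 holds for every twist $E'$ of $E$ by a quadratic character unramified at $5$.*

Proof: By the proof of Lemma 4.1, inertia at $29$ contains an element acting on $T$ by $-1$, and the same is true for $E'$. So $z:=-1$ is a central element of $H$. Prop. 1.2 and Lemma 2.2 apply to each eigenspace of $z$ separately. Since $z$ acts by $-1$ on $L$ and $L'$, only the $(-1)$-eigenspace enters into the proof of Prop. 3.2. Hence already the $(-1)$-eigenspace of $X$ does not lie in $\mathfrak M_H(G)$.

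Let $K^+$ be the fixed field of $z$. It is generated by the $x$-coordinates of the points of $E[5^\infty]$, so it is the same field for $E$ and $E'$. We use the description of the local conditions in the proof of Lemma 2.2. As $[K_\infty:K^+]=2$, it identifies the $(-1)$-eigenspace of the Selmer group with the group of homomorphisms $G_{K^+}\to E[5^\infty]$ which send each decomposition group above $5$ into the corresponding kernel of reduction and vanish on all other decomposition groups.

An isomorphism $E\cong E'$ over $\overline{\mathbb Q}$ identifies these groups for the two curves, equivariantly for an open subgroup of $G_{\mathbb Q}$. $\square$

**Proposition 5.2:** *Let $k$ be any number field and $K'/k$ a $p$-adic Lie extension containing $K_\infty$. Put $G':=\mathrm{Gal}(K'/k)$ and $H':=\mathrm{Gal}(K'/k^{cyc})$. Then the dual Selmer group $X'$ of $E$ over $K'$ does not lie in $\mathfrak M_{H'}(G')$.*

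Proof: The kernel of restriction from $K_\infty$ to $K'$ consists of homomorphisms $G_{K_\infty}\to E[5^\infty]$ which vanish on $G_{K'}$. The extension $kK_\infty/K_\infty$ is finite, and $\mathrm{Gal}(K'/kK_\infty)$ is topologically finitely generated. Hence the cokernel of $X'\to X$ is finitely generated over $\mathbb Z_5$. If $5^nX'$ were finitely generated over $\Lambda(H')$ then $5^nX$ would be finitely generated over $\Lambda(H)$, contrary to Thm. 4.5. $\square$
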